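\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}\newcommand{\T}{\mathbb T}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\MEM}{\mathsf{MEM}}\newcommand{\MT}{\mathsf{MT}}
\newcommand{\oH}{\operatorname{H}}\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}\newcommand{\Li}{\operatorname{Li}}
\newcommand{\ad}{\operatorname{ad}}\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\CA}{\mathcal A}\newcommand{\CC}{\mathcal C}\newcommand{\CD}{\mathcal D}
\newcommand{\CE}{\mathcal E}\newcommand{\CK}{\mathcal K}\newcommand{\CL}{\mathcal L}
\newcommand{\CS}{\mathcal S}\newcommand{\CT}{\mathcal T}
\newcommand{\fe}{\mathfrak e}\newcommand{\fk}{\mathfrak k}\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}\newcommand{\fs}{\mathfrak s}
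\newcommand{\fu}{\mathfrak u}\newcommand{\fz}{\mathfrak z}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{remarks}[thm]{Remarks}
\newtheorem{examples}[thm]{Examples}

\begin{document}

\title[Second extension groups of mixed elliptic motives]{Second extension groups of universal mixed elliptic motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $\GL_d(\Q)$ has no homology with coefficients in certain adelic Orlik--Solomon modules. From this we deduce the analogue of Beilinson's conjecture proposed by Hain and Matsumoto: the real regulator is injective on the second extension groups of universal mixed elliptic motives.
\end{abstract}

\maketitle

\section{Introduction}

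\subsection{Vanishing of some homologies of general linear groups}
Let $V$ be a vector space over $\Q$ of dimension $d\geq1$. Fix an integer $n\geq 1$ and put $V_f:=V\otimes\A_f^n$, where $\A_f$ is the ring of finite adeles. The space of locally constant compactly supported functions on a space $\Omega$ is denoted by $\CS(\Omega)$.

A set $\CL$ of lines in $V^*$ has an Orlik--Solomon algebra $O(\CL)$ over $\Q$, with a generator $e_\ell$ for each line $\Q\ell\in\CL$ (see \cite{OT}). It is a subalgebra of the algebra $O$ attached to the set of all lines. We have $O(\CL)=\bigoplus_{U\subset V^*}O_U(\CL)$, where $O_U(\CL)$ is spanned by the products over bases of $U$.

\begin{dfn}
For $u\in V_f$, let $\CL_u$ be the set of lines $\Q\ell$ with $\ell(u)\neq0$. Let $A(V)$ be the space of locally constant compactly supported functions $\phi:V_f\to O$ such that $\phi(u)\in O_{V^*}(\CL_u)$ for all $u$.
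\end{dfn}

\begin{examples}\label{ex}
(a) If $d=1$, then $A(V)=\CS(V_f\setminus 0)$.

(b) If $d=2$, then $A(V)$ is the kernel of $\bigoplus_X\CS(V_f\setminus X_f)\to\CS(V_f\setminus0)$, where $X$ runs over the lines in $V$.
\end{examples}

We view $\GL(V)$ as a discrete group. Let $F$ be an irreducible subrepresentation of a tensor power of $V^*$.

\begin{thm}\label{van}
If $d>n$, then $\oH_i(\GL(V);A(V)\otimes F)=0$ for all $i$.
\end{thm}

For $d=n=2$ there is homology. In degree zero it consists of cusp forms and a boundary term. Let $B$ be the stabilizer of a line $X\subset V$, and let $\CK_F$ be the kernel of the map
\begin{equation}\label{bd}
\oH_0(\GL(V);A(V)\otimes F)\to\oH_0(B;\CS(V_f\setminus X_f)\otimes F)
\end{equation}
given by Example \ref{ex}(b). The group $\GL_2(\A_f)$ acts on it through $\A_f^2$.

\begin{prp}\label{two}
The representation $\CK_F\otimes\C$ is a direct sum of pairwise inequivalent finite parts of cuspidal representations of weight $\dim F+1$. Their central characters all have the same absolute value.
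\end{prp}

\begin{remark}
The method is that of Li and Sun \cite{LS}. Franke's filtration reduces a global vanishing statement to one about induced representations, and the dominance of the exponents is what makes the latter true. In \cite{LS} dominance is played against the cohomological degree at the real place. Here it is played against the exponents of $\CS(V_f)$ at finite places. Deng \cite{Dg} has recently used Franke's theory to prove a vanishing theorem for the Steinberg homology of $\SL_d(\Z)$.
\end{remark}

\subsection{Second extension groups of universal mixed elliptic motives}
Let $H$ be the first homology of the universal elliptic curve over $\mathcal M_{1,1}$. Hain and Matsumoto \cite{HM} introduced the Tannakian category $\MEM$ of universal mixed elliptic motives (their $\MEM_1$). An object is a compatible family of Hodge, de Rham and $\ell$-adic local systems on $\mathcal M_{1,1}$. Its weight graded pieces are sums of the $S^kH(r)$, and its fibre at the tangent vector $\partial/\partial q$ is a mixed Tate motive over $\Z$. Our $S^kH(r)$ is their $S^k\mathbb H(k+r)$.

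Let $\fu_1$ be the Lie algebra of the unipotent radical of the Tannakian group of $\MEM$. By \cite{HM} it is generated by the odd zeta elements and by a copy of $S^kH(1)$ for each Eisenstein series of weight $k+2$. Its relations are dual to the groups $\Ext^2_{\MEM}$. Put
\[
d(k,j):=\dim S_{k+2}(\SL_2(\Z))+\begin{cases}1,&\text{if $j\geq2$ is even;}\\0,&\text{otherwise}\end{cases}
\]
when $k>0$ is even and $j\geq0$, and put $d(k,j):=0$ in all other cases. Using Brown's period computations \cite{Br1}, Hain and Matsumoto found $d(k,j)$ independent relations of type $S^kH(j+2)$. These are lifts of Pollack's relations \cite{Po}, and the relations giving the action of the zeta elements on the Eisenstein generators. They conjectured \cite[Conjecture 17.1(i)]{HM} that $\Ext^2_{\MEM}$ is computed by the regulator
\begin{equation}\label{reg}
\Ext^2_{\MEM}(\Q,S^kH(j+2))\otimes\R\to\oH^2_{\CD}(\mathcal M_{1,1},S^kH_\R(j+2))
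\end{equation}
to real Deligne cohomology. The part left open was injectivity, that is, the absence of further relations. This is our main result.

\begin{thm}\label{main}
The map \eqref{reg} is injective for all $k\geq0$ and $j\in\Z$, and its source has dimension $d(k,j)$. Thus the relations of Hain and Matsumoto give a presentation of $\fu_1$.
\end{thm}

The proof also shows where the objects of $\MEM$ come from. Let $\CE$ be the universal elliptic curve over the modular curve $Y(N)$.

\begin{thm}\label{geom}
The category $\MEM$ is contained in the Tannakian category generated by the direct images on $\mathcal M_{1,1}$ of the unipotent fundamental groups $\pi_1(\CE\setminus D,0)$, where $N\geq3$ and $D\subset\CE[N]\setminus0$.
\end{thm}

\begin{remarks}
(a) A relation that is invisible in Deligne cohomology can only be excluded by constructing enough objects. We construct them at all levels at once, where $\GL_d(\Q)$ acts, and then descend to level one. We make no claim about the faithfulness of $\fu_1$ on $\pi_1(\CE\setminus0)$ alone, or about the $\ell$-adic regulators.

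(b) The relation between depth filtrations and the homology of $\GL_d$ is due to Goncharov \cite{Go1,Go2}. Charlton, Radchenko and Rudenko \cite{CRR} described the depth graded multiple polylogarithms on a torus by the Koszul dual of the Steinberg module. Section \ref{sarr} is an adelic variant of this. Kupers, Rudenko and Sierra \cite{KRS} used the homology of general linear groups to construct all mixed Tate motives over a number field, where $\Ext^2$ is zero. Formulas for zeta elements as brackets with polar elements, like Lemma \ref{lz}, appear at level one in work of \'Ecalle and of Brown \cite{Br2}.
\end{remarks}

Theorems \ref{main} and \ref{geom} are deduced from Theorem \ref{van} and Proposition \ref{two} in Sections \ref{sarr}--\ref{sext}. The latter two results are proved in Sections \ref{sloc} and \ref{sglob}.

\section{Preliminaries on arrangements and symbols}\label{sarr}

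\subsection{Two exact sequences}
The condition $\ell(u)\neq0$ is open in $u$, and an element of $O(\CL_u)$ involves finitely many lines. Hence, for complexes of function spaces defined like $A(V)$, exactness may be checked separately at each $u\in V_f$: one cuts supports into small compact open sets.

For a parabolic subgroup $P$ of $\GL(V)$, let $X_P$ be the largest proper subspace in its flag (zero if $P=\GL(V)$), and put $M_P:=\CS(V_f\setminus X_{P,f})$. The nonzero flats of $\CL_u$ are the spaces $X^\perp$ with $u\notin X_f$. The lattice of flats has homology only in top degree, where it is $O_{V^*}(\CL_u)$ (see \cite[Section 4.5]{OT}). So the chain complex of the Tits building gives an exact sequence
\begin{equation}\label{flag}
0\to A(V)\to\bigoplus_{P\text{ minimal}}M_P\to\cdots\to\bigoplus_{P\text{ maximal}}M_P\to M_{\GL(V)}\to0.
\end{equation}

\begin{lem}\label{gen}
Let $\CL\subset\CL_u$ be finite. There is $v\in V$, annihilated by no line of $\CL$, such that the generators $\ell$ normalized by $\ell(v)=1$ take distinct values at $u$. Moreover, the algebra $O(\CL_u)$ is Koszul.
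\end{lem}
\begin{proof}
For distinct lines $\Q\ell,\Q\ell'\in\CL$, the linear map $v\mapsto\ell'(v)\ell(u)-\ell(v)\ell'(u)$ is nonzero. So $v$ only has to avoid finitely many proper subspaces.

The differences of the normalized generators give lines of $\CL_u$ inside $v^\perp$. By induction on the rank, these lie in a finite supersolvable set $\CL'\subset\CL_u$ with the same span. Then $\CL\cup\CL'$ is supersolvable by \cite[Theorem 4.3]{BEZ}, so its Orlik--Solomon algebra is Koszul by \cite{SY}. A directed union of Koszul algebras is Koszul.
\end{proof}

Define $\mathsf B^s(V)$ like $A(V)$, with $O_{V^*}(\CL_u)$ replaced by the sum of the spaces $O_{U_1}(\CL_u)\otimes\cdots\otimes O_{U_s}(\CL_u)$ over all decompositions $V^*=U_1\oplus\cdots\oplus U_s$ with $U_i\neq0$. At each $u$ these spaces form a direct summand of the degree $d$ part of the bar complex of $O(\CL_u)$. Lemma \ref{gen} therefore gives an exact sequence
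\begin{equation}\label{bar}
0\to C(V)\to\mathsf B^d(V)\to\cdots\to\mathsf B^1(V)=A(V)\to0,
\end{equation}
which defines $C(V)$.

The values of an element of $\mathsf B^d(V)$ are combinations of words $[\ell_1|\cdots|\ell_d]$ in independent lines. For independent linear forms, define $\theta(\ell):=[\ell]$ and
\[
\theta(\ell_1,\dots,\ell_r):=[\ell_1|\theta(\ell_2,\dots,\ell_r)]+\sum_{i=1}^{r-1}\big[\ell_i-\ell_{i+1}\,\big|\,\theta(\dots,\widehat{\ell_{i+1}},\dots)-\theta(\dots,\widehat{\ell_i},\dots)\big].
\]

\begin{lem}\label{theta}
Every element of $C(V)$ is a sum of elements $\theta(\ell_1,\dots,\ell_d)\otimes\phi$, where no $\ell_i$ and no $\ell_i-\ell_j$ $(i\neq j)$ vanishes on the support of $\phi\in\CS(V_f)$.
\end{lem}
\begin{proof}
The question is local in $u$. Let $c=\sum_wc_w[\ell_{w_1}|\cdots|\ell_{w_r}]$ be a bar cycle, with forms normalized as in Lemma \ref{gen}. We show by induction on $r$ that $c=\sum_wc_w\theta(\ell_{w_1},\dots,\ell_{w_r})$.

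The words of $c$ with a given first letter form a cycle after that letter is deleted. So the first terms in the definition of $\theta$ add up to $c$. Now fix $i$, the letters outside the positions $i,i+1$, and the plane $U$ spanned by the letters in these positions. Over such words $\sum c_we_{\ell_{w_i}}e_{\ell_{w_{i+1}}}=0$, which means that $\sum c_w([\ell_{w_i}]-[\ell_{w_{i+1}}])=0$. The form $\ell_{w_i}-\ell_{w_{i+1}}$ always spans $U\cap v^\perp$. Hence the remaining terms cancel.
\end{proof}

\subsection{Symbols}
From here to the end of Section \ref{sext} we take $n=2$. Duals of graded spaces are graded duals. They are linearly compact in each degree, and their tensor products, products and ideals are always completed.

Let $H=\Q x\oplus\Q y$ and $\T:=(\Q/\Z)^2$. Identify $\Sym(\Q^r\otimes H)$ with the polynomial ring in $p_1,\dots,p_r$, where $p_i=(X_i,Y_i)$. Let $\mathsf P_r$ be its dual, the space of polynomial functions on $\Q^r\otimes H$.

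A \emph{symbol} of rank $r$ is a $\GL_r(\Q)$-equivariant map $\mathsf B^r(\Q^r)\to\Q(p_1,\dots,p_r)$. Symbols form an algebra, with product dual to the deconcatenation of words. By evaluation on the cosets of $\widehat\Z^2$, a symbol of rank one is the same as a function $\psi(a|p)$ of $a\in\T\setminus0$ such that
\begin{equation}\label{dist}
\psi(a|p)=\sum_{\nu b=a}\psi(b|\nu p)\qquad\text{for all }\nu\in\Z\setminus\{0\}.
\end{equation}
For a symbol $\psi$ of rank $r$ and distinct $a_1,\dots,a_r\in\T\setminus0$, let $\Theta\psi(a_1,\dots,a_r)$ be its value on $\theta(\ell_1,\dots,\ell_r)\otimes\phi$. Here the $\ell_i$ are the coordinates, and $\phi$ is the characteristic function of $\prod_i(a_i+\widehat\Z^2)$. By Lemma \ref{theta} and equivariance, $\Theta\psi$ determines the restriction of $\psi$ to $C(\Q^r)$, and this restriction has polynomial values if $\Theta\psi$ does.

Let $D\subset\T\setminus0$ be finite. Let $\Pi$ be the algebra of sums of terms $f(p_1,\dots,p_r)t_{a_1}\cdots t_{a_r}$, with $f$ rational and $a_i\in D$. The product is concatenation, and words with a repeated letter are zero. The elements $x,y$ act by the derivations $\sum X_i$, $\sum Y_i$. For a symbol $\psi$ of rank one put $\psi_b:=\sum_{a\neq b}\psi(a-b|p)t_a$. Define a derivation $\partial_\psi$ commuting with $H$, and an operator $T_\psi$, by
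\[
\partial_\psi t_a:=[t_a,\psi_a],\qquad T_\psi f:=\psi_0f+\partial_\psi f.
\]
The recursion defining $\theta$ says exactly that
\begin{equation}\label{TT}
T_{\psi^1}\cdots T_{\psi^r}1=\sum\Theta(\psi^1\cdots\psi^r)(a_1,\dots,a_r)\,t_{a_1}\cdots t_{a_r}.
\end{equation}

\subsection{Relations among symbols}
Put $\CC_r:=\oH_0(\GL_r(\Q);C(\Q^r)\otimes\mathsf P_r)$ and $E:=\CC_1$. Then $\CC^*=\bigoplus_r\CC_r^*$ is the algebra of equivariant polynomial valued maps on the $C(\Q^r)$, and $\fe:=E^*$ is the space of polynomial symbols of rank one. The Orlik--Solomon product gives a surjection
\[
E\otimes E\to\oH_0(\GL_2(\Q);A(\Q^2)\otimes\mathsf P_2).
\]
Let $R\subset\wedge^2\fe$ be the dual of its target.

\begin{prp}\label{rel}
Let $\fz\subset\CC_2^*$ be a closed graded subspace with $\fz\cap\fe\fe=0$. Then the kernel of the homomorphism from the tensor algebra $\mathrm T(\fe\oplus\fz)$ to $\CC^*$ is generated by $R$.
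\end{prp}
\begin{proof}
Let $\mathsf A_r$ be the standard chain complex of $\GL_r(\Q)$ with coefficients in $A(\Q^r)\otimes\mathsf P_r$, with the $i$-chains in cohomological degree $r-i$. Block sum and the shuffle map make $\mathsf A:=\Q\oplus\bigoplus_{r\geq1}\mathsf A_r$ a differential graded algebra. The module $\mathsf B^s(\Q^r)\otimes\mathsf P_r$ is the sum of the modules induced from $\bigotimes_i A(\Q^{r_i})\otimes\mathsf P_{r_i}$, where $r_1+\dots+r_s=r$. So Shapiro's lemma and \eqref{bar} identify $\oH^0$ of the bar construction of $\mathsf A$ with the coalgebra $\CC$.

By Theorem \ref{van}, $\oH^2(\mathsf A)=R^*$ and $\oH^1(\mathsf A)=E\oplus Z$, where $Z:=\oH^1(\mathsf A_2)$. Consider the connected subalgebra formed by $\Q$, a graded complement of the coboundaries in degree one, and everything in higher degrees. It has the same $\oH^1$ and $\oH^2$. By passage to a minimal $A_\infty$-model, the dual of $\oH^0$ of its bar construction has generators $\fe\oplus Z^*$, and relations without linear terms indexed by $R$. These relations have rank two, so they are the elements of $R$ themselves. We get a homomorphism
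\[
\CC^*\to\mathrm T(\fe\oplus Z^*)/(R)
\]
which is the identity on $\fe$. In rank two and modulo $\fe\fe$, it is dual to the first map of the exact sequence $Z\to\CC_2\to E\otimes E$ coming from \eqref{bar}. It therefore embeds $\fz$ in $Z^*$ modulo $\fe\fe$. Hence $\mathrm T(\fe\oplus\fz)/(R)\to\CC^*$ has a left inverse.
\end{proof}

\section{Preliminaries on mixed elliptic motives}

\subsection{The category at infinite level}
By a \emph{system} we mean a lisse system of realizations \cite[Section 1]{De}: an admissible variation of mixed Hodge structures, an algebraic flat bundle over $\Q$ with its filtrations, and $\ell$-adic sheaves, together with comparison isomorphisms. Over a number field, the realization of mixed Tate motives is fully faithful, and its image is stable under subobjects \cite[2.14]{DG}.

Let $\CT$ be the category of systems on $\mathcal M_{1,1}$ over $\Q$ whose pullback to some $Y(N)$ has the following properties:
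\begin{itemize}
\item its weight graded pieces are sums of the $S^kH(r)$;
\item its fibres at the tangent vectors above $\partial/\partial q$ are mixed Tate motives over $\Q(\mu_N)$.
\end{itemize}
Here $Y(N)$ is the connected Galois cover of $\mathcal M_{1,1}$ over $\Q$ with group $\GL_2(\Z/N)$. We use the Betti fibre functor at the Tate curve with its standard level structure. The Tannakian group of $\CT$ is an extension of $\GL(H)\times\GL_2(\widehat\Z)$ by a pro-unipotent group, whose Lie algebra we call $\tilde\fu$.

The Tannakian group of $\MT(\Q^{\mathrm{ab}})$ maps to that of $\CT$. Fix a weight cocharacter of the former, and a Levi subgroup of the latter containing its image. Let $x,y$ be an eigenbasis of $H$, with $y$ the vanishing cycle. Everything is then bigraded by an $x$-degree and a $y$-degree, whose sum is minus the weight. We write torsion points as $a=a'x+a''y$, with $a',a''\in[0,1)$.

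Let $\fm=\bigoplus_{m\geq1}\fm_m$ be the motivic Lie algebra of $\Q^{\mathrm{ab}}$, so that $\oH^1(\fm)$ is the sum of the spaces $K_m:=K_{2m-1}(\Q^{\mathrm{ab}})\otimes\Q$. An element $\sigma\in\fm_m$ gives an element of $\tilde\fu$ of $y$-degree $m$. It commutes with the logarithm $\varepsilon+\mathbf n$ of the local monodromy, where $\varepsilon\in\mathfrak{gl}(H)$ sends $x$ to $y$ and $y$ to $0$, and $\mathbf n\in\tilde\fu$.

By \cite[Th\'eor\`eme 6.8]{DG}, the classes $\Li_m(\zeta)\in K_m$ at roots of unity satisfy only the distribution and inversion relations, and they span $K_m$ if $m\geq2$.

\subsection{Fundamental groups}\label{sfund}
We use the following standard facts (see \cite{De,Wi} for the first, and \cite{IN,Ha,HM} for the second).
\begin{itemize}
\item The unipotent fundamental groupoid of $\CE\setminus D$ between torsion sections is a pro-system on $Y(N)$. It is functorial in the curve and compatible with the formation of loops around punctures.
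\item At a cusp, $\CE$ degenerates to a polygon. The fibre of the groupoid is generated, by van Kampen's theorem, by the motivic groupoids of the components, glued at the tangential base points $0$ and $\infty$. Each component is $\mathbb G_m$ minus some roots of unity.
\end{itemize}
In particular the direct images of these systems lie in $\CT$. Each path torsor has a unique element of weight zero. We use these paths to identify the Lie algebras at all base points with
\[
\fp_D=\mathrm{Lie}(x,y,t_a:a\in D)\big/\big([x,y]-\textstyle\sum_at_a\big).
\]
The ideal generated by the $t_a$ is free on the elements $(\ad x)^i(\ad y)^jt_a$. Let $\fq_D$ be the quotient of $\fp_D$ by the brackets that contain some $t_a$ twice. It is again a pro-system. Let $\fk^r$ be the lower central series of the image $\fk$ of this ideal. Then $\fk^r/\fk^{r+1}$ is the space of polynomial Lie elements of length $r$ in $\Pi$.

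An element $\delta\in\tilde\fu$ acts on $\fq_D$ by a derivation $\delta_b$ for each torsion base point $b\notin D$. We have
\begin{equation}\label{inner}
\delta_0-\delta_b=\ad\gamma_b,\qquad\delta_0(t_a)=[\gamma_a,t_a],
\end{equation}
where $\gamma_b$ describes the action of $\delta$ on the chosen path from $0$ to $b$, and $\gamma_a$ is formed in $\fq_{D\setminus a}$. The paths between torsion points of $\CE$ itself form split torsors, so $\gamma_b\in\fk$.

We say that $\delta$ has \emph{depth at least} $r$ if $\delta_b(H)\subset\fk^r$ and $\gamma_b\in\fk^r$ for all $D$ and $b$. The second condition follows from the first, since $H$ has no invariants in $\fk^i/\fk^{i+1}$. Every element has depth at least one. For $\delta$ of depth at least $r$, \eqref{inner} gives $\delta_b[x,y]\in\fk^{r+1}$. As $\fk^r/\fk^{r+1}$ is a projective $\Sym H$-module, it contains a unique $\Psi_b$ with $\delta_b(h)\equiv[\Psi_b,h]$ for $h\in H$. Then $\gamma_b\equiv\Psi_0-\Psi_b$, and the leading term of $\delta_0$ is
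\[
\ad\Psi_0+\partial,\qquad\text{where }\partial H=0,\quad\partial t_a=[t_a,\Psi_a].
\]
Put $T_\delta f:=\Psi_0f+\partial f$. Depth is additive under brackets, and $T_{[\delta,\delta']}=[T_\delta,T_{\delta'}]$.

Filling in punctures shows that the coefficients of $\Psi_b$ do not depend on $D$. Translation shows that $\Psi_b$ is the translate of $\Psi_0$ by $b$. So for $r=1$ we have $\Psi_b=\psi_b$ for a function $\psi$ on $\T\setminus0$. This function is compatible with isogenies, and multiplication by $\nu$ gives \eqref{dist}. We call $\psi\in\fe$ the \emph{symbol} of $\delta$. It vanishes exactly when $\delta$ has depth at least two. Dually we get a map
\begin{equation}\label{eis}
E\to\oH^1(\tilde\fu).
\end{equation}

\section{Leading terms at the cusp}

Let $B_k$ be the Bernoulli polynomials. Let $\eta\in\fq_D$ be the logarithm of the loop around $0$ in the identity component of the polygon.

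\begin{lem}\label{leta}
One has $\eta=y+\sum_a\beta_a(X)t_a$, where
\[
\beta_a(X):=\frac{e^{a'X}}{e^X-1}-\frac1X=\sum_{j\geq0}\frac{B_{j+1}(a')}{(j+1)!}X^j.
\]
The symbol of $\mathbf n$ is $\psi^{\mathbf n}(a|p)=\frac{d}{dX}\beta_a(X)$. The symbol of $\sigma\in\fm_m$ is $\psi^\sigma(a|p)=c(a)Y^{m-1}$. Here $c(a)=0$ if $a'\neq0$, and $c(a)=\pm\langle\sigma,\Li_m(e^{2\pi ia''})\rangle$ if $a'=0$, with a sign independent of $a$.
\end{lem}
\begin{proof}
As $\eta$ has $y$-degree one, it has the stated shape for some power series $\beta_a$. To find them we may take $D=\{a\}$. The paths of $y$-degree zero which go to $a$, and once around the polygon, are $e^{a'x}$ and $e^x$. The loop $\eta$ changes only when it is moved across the puncture. With the orientations for which $[x,y]=t_a$, this gives $(e^{\ad x}-1)\eta=e^{a'\ad x}t_a$, and the formula follows.

The monodromy fixes $\eta$. Modulo $\fk^2$ this reads $Y\frac{d}{dX}\beta_a-Y\psi^{\mathbf n}(a|p)=0$.

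Finally $\sigma(\eta)=[\varphi,\eta]$, where $\varphi$ describes the action of $\sigma$ on the path from $0$ to $1$ in the identity component. By \cite[Sections 5 and 6]{DG}, $\varphi$ is a Lie polynomial of degree $m$ in $\eta$ and the $t_a$ with $a'=0$, of the form
\begin{equation}\label{phi}
\varphi=\sum_ac(a)(\ad\eta)^{m-1}t_a+\varphi^{(2)},\qquad\varphi^{(2)}\in\fk^2.
\end{equation}
Reducing modulo $\fk^2$ gives the symbol of $\sigma$.
\end{proof}

For $m\geq2$ choose a closed complement $\fs_m\cong K_m^*$ of the commutators in $\fm_m$. Complex conjugation acts on $K_2$ by $-1$, and we choose $\fs_2$ with the same property. For $\sigma\in\fs_m$, let $z_\sigma\in\tilde\fu$ be the component of $\sigma$ of bidegree $(m,m)$. The symbol of $\sigma$ comes from its component of $x$-degree one, so $z_\sigma$ has depth at least two. Define
\[
\omega(a|p):=\frac{B_{m-1}(a')}{(m-1)!}\cdot\frac{X^{m-2}}{Y},
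\]
with $B_1(0)$ replaced by $0$. This satisfies \eqref{dist}.

\begin{lem}\label{lz}
One has $T_{z_\sigma}=[T_{\psi^\sigma},T_\omega]$.
\end{lem}
\begin{proof}
Write $\psi=\psi^\sigma$ and $\kappa(a|p)=\beta_a(X)/Y$, so that $\eta=y+[y,\kappa_0]$. The component of $\sigma$ of $x$-degree one sends $y$ exactly to $[\psi_0,y]$. The sum of the other components has depth at least two; let $\Psi_0$ be its leading term. Modulo $\fk^3$, the equation $\sigma(\eta)=[\varphi,\eta]$ becomes
\[
[\Psi_0,y]+[y,\partial_\psi\kappa_0]=[\varphi-\psi_0,y].
\]
The derivation $\ad\kappa_0+\partial_\kappa$ sends $y$ to $y-\eta$. It kills $t_a$ when $a'=0$, because $\kappa$ depends only on first coordinates. So \eqref{phi} gives $\varphi-\psi_0\equiv\varphi^{(2)}-(\ad\kappa_0+\partial_\kappa)\psi_0$, and therefore
\[
\Psi_0=\varphi^{(2)}+[T_\psi,T_\kappa]1.
\]
Take the part of $x$-degree $m$. The leading term of $\varphi^{(2)}$ has $x$-degree two, so for $m>2$ we get $[T_\psi,T_\omega]1$.

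For $m=2$ there are two further terms: $\varphi^{(2)}$, and the contribution of $B_1(0)=-\frac12$. Both are odd under $(a_i,p_i)\mapsto(-a_i,-p_i)$, the first by the choice of $\fs_2$. But $[T_\psi,T_\omega]1$ is even by \eqref{dist}, and $\Psi_0$ is even by functoriality for $[-1]$. So the two terms cancel.

Thus the two operators agree on $1$. Each is determined by its value on $1$ and the translates of this value, by the same formula.
\end{proof}

By \eqref{TT}, $\Theta(\psi^\sigma\omega-\omega\psi^\sigma)$ has polynomial values. So $\psi^\sigma\omega-\omega\psi^\sigma$ restricts to an element $\bar z_\sigma\in\CC_2^*$.

\begin{lem}\label{indep}
If $\sigma\in\fs_m$ is nonzero, then $\bar z_\sigma\notin\fe\fe$.
\end{lem}
\begin{proof}
Put $j=m-2$. Let $\chi$ be a Dirichlet character modulo $N\geq2$ with $\chi(-1)=(-1)^{j+1}$. Let $\phi$ be the function on $\T^2$ equal to $\chi(\det(Na_1,Na_2))$ on pairs of $N$-torsion points, and zero elsewhere. For a symbol of rank two, let $G(p_1,p_2)$ be its value on $[\ell_1|\ell_2]\otimes\phi$. Then $G(-p_1,p_2)=\chi(-1)G(p_1,p_2)$. The value on $\theta(\ell_1,\ell_2)\otimes\phi\in C(\Q^2)\otimes\C$ is
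\[
G^\sharp:=G(p_1,p_2)+\chi(-1)G(p_2,p_1+p_2)-G(p_1,p_1+p_2).
\]
The $\SL(H)$-invariant polynomials of degree $2j$ are the multiples of $\Delta^j$, where $\Delta:=X_1Y_2-X_2Y_1$. For an element of $\fe\fe$, the function $G$ is a polynomial, and its invariant part in degree $2j$ vanishes by parity. The same then holds for $G^\sharp$.

For $\psi^\sigma\omega-\omega\psi^\sigma$ we find
\[
G=\Lambda\Big(\frac{(-Y_1)^{j+1}X_2^j}{Y_2}-\frac{X_1^jY_2^{j+1}}{Y_1}\Big),
\]
where
\[
\Lambda:=\frac N{(j+1)!}\sum_{\alpha=1}^{N-1}\chi(\alpha)c\big(\tfrac\alpha Ny\big)\cdot\sum_{\alpha=1}^{N-1}\chi(\alpha)B_{j+1}\big(\tfrac\alpha N\big).
\]
With $p_3:=-p_1-p_2$ we have $G^\sharp=G(p_1,p_2)+G(p_2,p_3)+G(p_3,p_1)$. This is the cyclic sum of $\Lambda X_2^j\sum_{i=0}^j(-Y_1)^iY_3^{j-i}$. The part of this summand of degree $j$ in $p_1$ is $\Lambda(j+1)(-X_2Y_1)^j$, whose invariant part is $\Lambda\Delta^j$. So the invariant part of $G^\sharp$ is $3\Lambda\Delta^j$.

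Let $\chi$ run over the nontrivial primitive characters of the given parity and, if $m$ is odd, the trivial character modulo $2$. The Bernoulli sum in $\Lambda$ is then nonzero. The elements $\sum_\alpha\chi(\alpha)\Li_m(e^{2\pi i\alpha/N})$ span $K_m\otimes\C$, so $\Lambda\neq0$ for some $\chi$.
\end{proof}

\section{Second extension groups}\label{sext}

\subsection{Generators}
Let $\Omega$ be one of the following spaces: $\A_f^2$, with coordinate $\xi$; the cone $\{(\xi,w)\in\A_f^2\times\A_f^2:\xi\cdot w=0\}$; or the open subset $w\neq0$ of this cone. Let $\Omega^1$ be the part where $\xi$ is a primitive vector of $\widehat\Z^2$.

\begin{lem}\label{horo}
Let $s\geq2$. The map $\phi\mapsto\sum_{\nu\in\Q^\times}\nu^{-s}\phi(\nu\xi,w)$ identifies the quotient of $\CS(\Omega)\otimes\C$ by the relations $\phi(\nu\xi,w)=\nu^s\phi(\xi,w)$ with the functions in $\CS(\Omega^1)\otimes\C$ of parity $(-1)^s$ in $\xi$.
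\end{lem}
\begin{proof}
Consider one isotypic part for $\widehat\Z^\times$. In the first two cases it is a restricted tensor product over the primes. The relation for $\nu=p$ is given by an operator $1-c\,\tau$ on the $p$-th factor, where $\tau$ is dilation by $p$ and $|c|=p^{-s}$. This operator is injective, and it is invertible on the functions on $\{\xi=0\}$. So $\sum_{i\in\Z}c^i\tau^i$ identifies its cokernel with the functions on the local factor of $\Omega^1$. The product of these series converges, which proves the first two cases. Injectivity also shows that the higher homology of $\Q^\times$ vanishes. The third case follows by taking the kernel of restriction to $w=0$.
\end{proof}

By the Fourier expansion of $B_{k+2}$, the coefficient of $X^k$ in $\psi^{\mathbf n}(\phi)$ is a nonzero constant times this sum for $\widehat\phi$, with $s=k+2$ and $\xi=(1,0)$. The other primitive vectors are obtained by conjugating $\mathbf n$ by $\GL_2(\widehat\Z)$.

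\begin{lem}\label{h1}
The map \eqref{eis} is injective, and $\oH^1(\tilde\fu)=E+\bigoplus_{m\geq1}K_m$.
\end{lem}
\begin{proof}
Consider an extension of $\Q$ by $S^kH(r)$ over $Y(N)$. Suppose first that it splits as a local system. Then it is trivial if $k>0$. If $k=0$ it is constant, and its class lies in $K_r$ by the condition at the cusps.

In general its class in $\oH^1(Y(N)(\C),S^kH(r))$ is a Galois invariant Hodge class. Cuspidal cohomology contains no Hodge classes. So this class is determined by its residues, and it vanishes unless $r=1$. By Galois invariance, the residues form a function of parity $(-1)^k$ on the primitive vectors of $\widehat\Z^2$, of mean zero if $k=0$.

The residues of the classes \eqref{eis} are given by $\psi^{\mathbf n}$ and its conjugates. For $k>0$, the spaces $\CS(\A_f^2\setminus0)$ and $\CS(\A_f^2)$ have the same twisted coinvariants, and Lemma \ref{horo} shows that the residue map is bijective. For $k=0$ there is an exact sequence
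\[
\Q^\times\otimes\Q\to\CS(\A_f^2\setminus0)_{\Q^\times}\to\CS(\A_f^2)_{\Q^\times}\to\Q\to0.
\]
So all residues of mean zero occur. The kernel of the residue map is spanned by the characteristic functions of the sets $p^{-1}\widehat\Z^2\setminus\widehat\Z^2$, for $p$ prime. On these, $\psi^\sigma$ takes the values $\pm\langle\sigma,\log p\rangle$ for $\sigma\in\fm_1$. So they remain independent in $\oH^1(\tilde\fu)$.
\end{proof}

Let $\fu$ be the quotient of $\tilde\fu$ by the ideal generated by the elements of weight $-2$ with zero symbol. These act trivially on $\fq_D$, since $\fk^2$ has weights at most $-4$. By Lemma \ref{h1}, $\oH^1(\fu)=E\oplus\bigoplus_{m\geq2}K_m$. So a lift of $\fe$, together with the $z_\sigma$, is a minimal set of generators of $\fu$.

\subsection{Cup products}
Let $\fz$ be the span of the $\bar z_\sigma$, and let $L$ be the free Lie algebra on $\fe\oplus\fz$. Grade it by rank, with $\fe$ in rank one and $\fz$ in rank two. Write $\fu=L/I$.

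\begin{lem}\label{lead}
If $w\in L$ acts trivially on every $\fq_D$, then its component of lowest rank lies in the ideal generated by $R$.
\end{lem}
\begin{proof}
Let $w_r$ be this component. Then $w$ has depth at least $r$, and $T_{w_r}1=0$. By \eqref{TT} and Lemma \ref{lz}, the image of $w_r$ in $\CC_r^*$ is zero. Apply Proposition \ref{rel}, whose hypothesis is Lemma \ref{indep}.
\end{proof}

The rank two components of the elements of $I$ form the annihilator of the kernel of the cup product on $E\otimes E$. By Lemma \ref{lead} they lie in $R$. So the cup product induces a map
\begin{equation}\label{cup}
R^*=\oH_0(\GL_2(\Q);A(\Q^2)\otimes\mathsf P_2)\to\oH^2(\fu).
\end{equation}
Write a point of $\Q^2\otimes H$ as $u'x+u''y$. The polynomials in $\mathsf P_2$ killed by $\varepsilon$ form the sum, over $k,j\geq0$, of the irreducible representations
\[
F=F_{k,j}:=\{f(u')\det(u',u'')^j:\ f\text{ is homogeneous of degree }k\}.
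\]
The part of \eqref{cup} belonging to $F_{k,j}$ gives classes with coefficients in $S^kH(j+2)$.

These classes have two invariants. The first is the \emph{residue} at the cusp, the functional $\sigma\mapsto\alpha(\mathbf n,\sigma)$ on $\fm_{j+1}$, where $\alpha$ is a representing cocycle killed by $\varepsilon$. It is well defined because $[\varepsilon+\mathbf n,\sigma]=0$. Conjugation by $\GL_2(\widehat\Z)$ gives the residues at the other cusps. The second is the \emph{cuspidal regulator}, the cuspidal part of the image in
\[
\varinjlim_N\oH^2_\CD(Y(N),S^kH_\R(j+2))\subset\varinjlim_N\oH^1(Y(N)(\C),S^kH_\C).
\]
In Deligne cohomology the classes \eqref{eis} are determined by their residues, up to constants. So up to constants they span the same space as Beilinson's Eisenstein classes. We need the following result, which is due to Beilinson \cite{Be} for $k=0$. For general $k$, see \cite[Section 5]{DS} and \cite{Ge}.

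\begin{thm}\label{beil}
Let $k,j\geq0$. The cuspidal regulators of the cup products of two Eisenstein classes, contracted to $S^kH(j+2)$, have a nonzero projection to the isotypic component of every cuspidal representation of weight $k+2$.
\end{thm}

\begin{prp}\label{inj}
Let $F=F_{k,j}$. An element of $\oH_0(\GL_2(\Q);A(\Q^2)\otimes F)$ whose residues all vanish lies in $\CK_F$. The cuspidal regulator is injective on $\CK_F\otimes\C$. Consequently \eqref{cup} is injective.
\end{prp}
\begin{proof}
Let $X=\ker\ell_2$, and let $U$ be the unipotent radical of $B$. Take the Fourier transform in the variable $\ell_1(u)$, with dual variable $\xi$, and put $w=\ell_2(u)$. As $U(\Q)$ is dense in $U(\A_f)$, the $U$-coinvariants of $\CS(V_f\setminus X_f)\otimes F$ are $\CS(\Omega)\otimes F_U$, where $\Omega=\{\xi\cdot w=0,\ w\neq0\}$. The line $F_U$ is detected by the coefficient of $\ell_1(u')^{k+j}\ell_2(u'')^j$.

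On $[\ell_1|\ell_2]\otimes\phi\otimes F$, the symbol $\psi^{\mathbf n}\psi^\sigma$ factors through these coinvariants. It is the sum of Lemma \ref{horo} at $\xi=(1,0)$, with $s=k+j+2$, followed by the distribution $\pm\langle\sigma,\Li_{j+1}\rangle$ on $\xi^\perp\setminus0$. The residue is given by $\psi^{\mathbf n}\psi^\sigma-\psi^\sigma\psi^{\mathbf n}$, so it is the composition of this functional with \eqref{bd}. Now let $\sigma$ and the cusp vary. These functionals separate the points of the target of \eqref{bd}: use Lemma \ref{horo} for the first factor of the diagonal torus, and the presentation of the span of the $\Li_{j+1}(\zeta)$ for the second. This proves the first assertion.

The same description shows that, for $\GL_2(\A_f)$, the target of \eqref{bd} is built from representations induced from Hecke characters. So it has no cuspidal constituent. The cuspidal regulator is $\GL_2(\A_f)$-equivariant, by the compatibility with isogenies. By Theorem \ref{beil}, $\CK_F\otimes\C$ therefore maps nontrivially to each cuspidal isotypic component. These components are indexed by all the cuspidal representations of weight $k+2$ whose central character has a given absolute value. By Proposition \ref{two}, every irreducible summand of $\CK_F\otimes\C$ is one of them and occurs once. So no summand is killed.
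\end{proof}

\begin{prp}\label{infty}
The map \eqref{cup} is bijective, and $\fu$ acts faithfully on the family of all $\fq_D$.
\end{prp}
\begin{proof}
By Proposition \ref{inj}, every element of $R$ is the rank two component of an element of $I$. Let $I_0\subset I$ be the ideal generated by a lift of $R$, and let $I_1\supset I$ be the kernel of the action. By Lemma \ref{lead}, the lowest rank of an element of $I_1$ can be raised by subtracting an element of $I_0$. The rank is bounded in each weight, so $I_0=I=I_1$. Hence $\oH_2(\fu)=I/[L,I]$ is isomorphic to $R$.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{geom}}
We first check that $\MEM$ consists of the objects of $\CT$ on which $\GL_2(\widehat\Z)$ and the weight $-2$ part of $\tilde\fu$ act trivially. The first condition says that the graded pieces are sums of the $S^kH(r)$ on $\mathcal M_{1,1}$ itself. The fibre at $\partial/\partial q$ is then a mixed Tate motive over $\Q$, by Galois descent \cite[Section 2]{DG}. It is unramified exactly when $\fm_1$ acts trivially.

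Commutators in $\tilde\fu$ have $y$-degree at least two. So Lemmas \ref{leta} and \ref{h1} show that $\fm_1$ maps into the weight $-2$ part. It maps onto the $\GL_2(\widehat\Z)$-coinvariants of that part, which are dual to $\Q^\times\otimes\Q$. Thus the second condition says that the fibre is unramified. In that case the $\ell$-adic sheaves extend over $\Z[1/\ell]$, as \cite{HM} requires. Indeed their geometric monodromy on $Y(\ell^2)$ is pro-$\ell$, so Grothendieck's specialization theorem applies.

It follows that $\fu_1$ is a quotient of $\fu$, and Theorem \ref{geom} follows from Proposition \ref{infty}.

Choose minimal generators of $\fu$ that are stable under the Levi subgroup. The kernel of $\fu\to\fu_1$ is generated by some of them: those of weight $-2$, and those in nontrivial $\GL_2(\widehat\Z)$-types. By the five term exact sequence, $\oH^2(\fu_1)$ injects into $\oH^2(\fu)^{\GL_2(\widehat\Z)}$. So $\Ext^2_{\MEM}(\Q,S^kH(j+2))$ vanishes for $j<0$. For $j\geq0$, Propositions \ref{inj} and \ref{infty} show that the kernel of the residue
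\[
\Ext^2_{\MEM}(\Q,S^kH(j+2))\to\Ext^1_{\MT(\Z)}(\Q,\Q(j+1))
\]
embeds in the $\GL_2(\widehat\Z)$-invariants of $\CK_{F_{k,j}}$.

Take an element of the kernel of \eqref{reg}. Residues commute with regulators, so its residue is zero by Borel's theorem on the regulators of $K_{2j+1}(\Z)$. It therefore lies in $\CK_{F_{k,j}}\otimes\R$, and it is zero by Proposition \ref{inj}. Thus \eqref{reg} is injective.

The target of \eqref{reg} vanishes if $k$ is zero or odd. For the other $k$, the invariants of $\CK_{F_{k,j}}$ have dimension at most $\dim S_{k+2}(\SL_2(\Z))$, by Proposition \ref{two}. So the source has dimension at most $d(k,j)$. The opposite inequality is the result of \cite{HM} recalled in the Introduction. This proves Theorem \ref{main}.

\section{A result on $p$-adic general linear groups}\label{sloc}

In this section $V$ is a vector space of dimension $d$ over $\Q_p$, and representations are smooth and complex. Let $Q$ be the stabilizer of a flag $0=X_0\subset\cdots\subset X_s=V$, with block sizes $d_1,\dots,d_s$ and modulus character $\delta_Q$. Let $\tau=\bigotimes_i\tau_i$ be a representation of its Levi quotient. We assume that $\tau_i|\det|^{-\lambda_i}$ is irreducible and unitarizable, where the real numbers $\lambda_i$ satisfy
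\begin{equation}\label{bound}
\lambda_i\leq(d-d_i)/2\qquad(1\leq i\leq s).
\end{equation}
For $u\in V^n$, let $\langle u\rangle$ be the span of its entries. For $r=(r_1,\dots,r_s)$, let $\Omega_r\subset V^n$ be the locally closed set where $(\langle u\rangle\cap X_i)/(\langle u\rangle\cap X_{i-1})$ has dimension $r_i$ for all $i$.

\begin{prp}\label{loc}
Suppose that $r_i<d_i$ for some $i$, and let $j$ be the largest such index. Assume that $\Ext^*_Q(\CS(\Omega_r),\delta_Q^{1/2}\tau)\neq0$. Then $\lambda_j=(d-d_j)/2$. If $\tau_j$ is unramified, then it is a character. If $\tau_j$ is a character, then $r_j=0$.
\end{prp}
\begin{proof}
The extension groups are dual to $\oH_*(Q;\CS(\Omega_r)\otimes\delta_Q^{-1/2}\tau^\vee)$. Put $c=d_j-r_j$. The map $u\mapsto W:=X_{j-1}+\langle u\rangle$ sends $\Omega_r$ to a single $Q$-orbit. This orbit consists of the subspaces of codimension $c$ that contain $X_{j-1}$ and are transversal to $X_j$. Its tangent space is $\mathrm{Hom}(W/X_{j-1},V/W)$. By Shapiro's lemma we may pass to the stabilizer of $W$ and the fibre over $W$, twisting by the absolute value of the determinant on this tangent space.

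The elements of $Q$ that fix $W$ pointwise form a normal subgroup $\GL_c\ltimes\mathrm{Hom}(V/W,W\cap X_j)$ of the stabilizer. It acts trivially on the fibre and on the $\tau_i$ with $i\neq j$. Let $J$ be the normalized Jacquet module of $\tau_j^\vee$ of type $(r_j,c)$. We conclude that $\oH_*(\GL_c;J\otimes|\det|^e)\neq0$, where, in an obvious notation,
\[
e=(r_j+d_{>j})-\frac{d_{>j}-d_{<j}}2-\frac{r_j}2=\frac{d-c}2.
\]
So a constituent of $J\otimes|\det|^e$ has the supercuspidal support of the trivial representation of $\GL_c$. Hence $|\cdot|^{(d-1)/2}$ occurs in the supercuspidal support of $\tau_j$.

By Tadi\'c's classification \cite{Ta}, the exponents in the supercuspidal support of an irreducible unitary representation of $\GL_m$ are at most $(m-1)/2$. For an unramified one, equality occurs only for characters. Together with \eqref{bound}, this gives the first two assertions. If $\tau_j$ is a character, then $\GL_c$ acts on $J$ with exponent $r_j/2-\lambda_j$. So $\lambda_j=(d-d_j)/2+r_j$, and $r_j=0$.
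\end{proof}

\section{Proofs of Theorem \ref{van} and Proposition \ref{two}}\label{sglob}

We return to the notation of the Introduction, put $G=\GL(V)$, and extend scalars to $\C$.

\subsection{Passage to automorphic forms}
By a \emph{diagram} $\CD$ we mean a family of bounded complexes $\CD_P$ of smooth $P(\A_f)$-modules, indexed by the standard parabolic subgroups, with compatible $P'(\A_f)$-maps $\CD_P\to\CD_{P'}$ for $P'\subset P$. Let $\mathrm{Tot}(\CD)$ be the total complex of
\[
\bigoplus_P\RHom_{P(\A_f)}(M_P,\CD_P).
\]
It is formed with the standard resolutions, and $P$ is placed in the degree equal to its number of cuts.

Let $L_P$ be the Levi quotient of $P$, and let $\CA(L_P)$ be its space of automorphic forms, with no condition on the centre. Put $K_P:=P(\R)\cap\mathrm O(d)$. We take for $\CD_P$ the relative Lie algebra complex
\[
C^*(\mathrm{Lie}\,P,K_P;\CA(L_P)\otimes F^*).
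\]
The maps are given by restriction and constant terms. Then
\begin{equation}\label{tot}
\oH^{i+d-1}(\mathrm{Tot}(\CD))=\oH_i(G(\Q);A(V)\otimes F)^*.
\end{equation}
To see this, first use all smooth functions on $P(\Q)\backslash P(\A)$ in place of $\CA(L_P)$. The resulting de Rham complex computes the derived smooth induction of $F^*$ from $P(\Q)$ to $P(\A_f)$. By adjunction, the $P$-term computes $\oH^*(P(\Q);(M_P\otimes F)^*)$, and \eqref{flag} gives \eqref{tot}. The constant term map to the smooth functions on $L_P(\Q)\backslash L_P(\A)$ is a quasi-isomorphism, by Nomizu's theorem. So is the inclusion of $\CA(L_P)$ in these functions, by Franke \cite[Theorem 18]{Fr}.

By Wigner's lemma, we may keep only the summand of $\CA(L_P)$ whose induction to $G$ has the generalized infinitesimal character of $F$.

\subsection{Franke's filtration}
Exponents are normalized as for induction to $G$, and $\rho^\vee$ is the half sum of the positive coroots of $G$. Filter $\CA(L_P)$ by the maximum of $\langle\mu_+,\rho^\vee\rangle$ over the exponents $\mu$ of the constant terms. Here $\mu_+$ is the Langlands retraction for $L_P$, the least $L_P$-dominant element above $\mu$. This filtration is finite.

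We use Franke's theorem \cite[Theorem 14]{Fr} in the form of \cite[Theorems 3.2 and 3.3]{LS}. Constant terms identify the $t$-th graded piece with the sum of the representations induced from the spaces $\CA^{\bar2}(L_Q)_\lambda$ of almost square integrable forms. The sum is over $Q\subset P$, and over $\lambda=(\lambda_1,\dots,\lambda_s)$ strictly dominant for $L_P$ with $\langle\lambda,\rho^\vee\rangle=t$. Moreover, $\CA^{\bar2}(L_Q)_\lambda$ is a direct summand of a sum of representations induced from $\pi\otimes\Sym(\mathfrak a^*)$. Here $\pi$ is the twist by $\lambda$ of a unitary discrete automorphic representation of a Levi subgroup of $L_Q$, and $\mathfrak a$ is the Lie algebra of the centre of that subgroup.

The retraction can only decrease when $P$ is made smaller. So we have a filtration of the diagram $\CD$. On graded pieces, the map from $P$ to $P'$ sends the $(Q,\lambda)$-summand to the $(Q\cap P',\lambda)$-summand. We filter further by the number of blocks of $Q$, and apply Shapiro's lemma. Then $\mathrm{Tot}(\CD)$ has a finite filtration whose graded pieces are sums of the complexes
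\[
\mathrm{Tot}_{Q,\lambda}:=\bigoplus_P\RHom_{Q(\A_f)}(M_P,\CD_{Q,\lambda}),
\]
where
\[
\CD_{Q,\lambda}:=C^*(\mathrm{Lie}\,Q,K_Q;\delta_Q^{1/2}\CA^{\bar2}(L_Q)_\lambda\otimes F^*).
\]
The sum is over those $P\supset Q$ which keep every cut $i$ of $Q$ with $\lambda_i\leq\lambda_{i+1}$.

\begin{lem}\label{acyc}
The complex $\mathrm{Tot}_{Q,\lambda}$ is acyclic if $d>n$, or if $\lambda_i>\lambda_{i+1}$ for some $i$.
\end{lem}
\begin{proof}
Let $X_i$ and $d_i$ be the flag and the block sizes of $Q$. Let $b$ be minimal with $\lambda_b>\lambda_{b+1}>\cdots>\lambda_s$. The module $M_P$ depends only on the last cut of $P$. If $\lambda_i>\lambda_{i+1}$ for some $i<b-1$, then adding the cut $i$ pairs off all the terms isomorphically, and we are done. So we may assume that $\lambda_b=\max_i\lambda_i$. Adding the cut $b$ pairs off the terms whose last cut exceeds $b$. What remains is a shift of
\[
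\RHom_{Q(\A_f)}\big(M,\CD_{Q,\lambda}\big),\qquad M:=\CS(X_{b,f}\setminus X_{b-1,f}).
\]

The cohomology of $\mathfrak a$ with coefficients in $\Sym(\mathfrak a^*)$ is $\C$, in degree zero. An admissible direct sum is also a direct product in the smooth category. So it suffices to prove that $\Ext^*_{Q(\A_f)}(M,\delta_Q^{1/2}\tau_f)=0$ whenever $\tau=\bigotimes_i\tau_i$ has the following properties. Each $\tau_i|\det|^{-\lambda_i}$ is unitarily induced from a discrete automorphic representation, and the induction of $\tau$ has the infinitesimal character of $F$.

As $F$ lies in a tensor power of $V^*$, its infinitesimal character consists of $d$ distinct elements of $\frac{d-1}2-\Z_{\geq0}$. They are distributed among the blocks, and $\lambda_i$ is the mean of those in the $i$-th block. This gives \eqref{bound}. If equality holds for $i$, then the $i$-th block has the largest entries, so $i=b$.

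Choose a prime $q$ at which $\tau$ is unramified. The spaces $(X_b\otimes\Q_q)^n$ and $(X_{b-1}\otimes\Q_q)^n$ are unions of strata $\Omega_r$ with $\sum_ir_i\leq n$, and with $r_i=0$ for $i>b$. Since $d>n$ or $b<s$, Proposition \ref{loc} applies to each of them. If none has nonzero extension groups, then the K\"unneth formula gives the vanishing for $\CS(X_{b,f})$ and $\CS(X_{b-1,f})$, and hence for $M$.

Otherwise the index $j$ of that proposition equals $b$. This forces $b=s$, and $\tau_{s,q}$ is a character. By strong approximation, $\tau_s$ is a character. Now $V_f\setminus X_{s-1,f}$ is the union over the primes $p$ of the open sets where $r_s\geq1$ at $p$. So $M$ has an increasing exhaustive filtration, each of whose quotients has a tensor factor $\CS(\Omega_r)$ with $r_s\geq1$ at some prime $p$. If such a factor had nonzero extension groups, Proposition \ref{loc} would give first $j=s$ and then $r_s=0$. So the extension groups of $M$ vanish.
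\end{proof}

Theorem \ref{van} follows from \eqref{tot} and Lemma \ref{acyc}.

\subsection{The case $d=n=2$}
By Lemma \ref{acyc}, we may replace $\CD$ by the subdiagram formed by the discrete spectrum of $G$ and the forms on $L_B$ with $\lambda_1<\lambda_2$. The cusp forms are a direct summand of this subdiagram, and they have cohomology in degree one. The characters $\chi\circ\det$ have cohomology in degrees zero and two. Hence $\CK_F^*$ is a quotient of the direct sum of the following two spaces:
\begin{itemize}
\item $\mathrm{Hom}_{G(\A_f)}(M_G,\bigoplus_\pi\pi_f)$, where $\pi$ runs once over the cuspidal representations that have cohomology with coefficients in $F^*$;
\item the kernel of $\Ext^1_{G(\A_f)}(M_G,\bigoplus_\chi\chi_f\circ\det)\to\oH^1(B(\Q);(M_B\otimes F)^*)$, where $\chi$ runs over the characters that contribute in degree zero.
\end{itemize}

We claim that the second space is zero. Put $M:=\CS(V_f)$. At a prime $p$, the matrices of rank one contribute nothing to the extension groups with $\chi_p\circ\det$, by Proposition \ref{loc}. The invertible matrices contribute only in degree zero. The zero matrix contributes only if $\chi_p=1$, and then in degrees zero and one. Its class in degree one is cancelled. Indeed, the Godement--Jacquet integral $\zeta_p(s)\zeta_p(s-1)$ has a pole at $s=0$, so the Haar measure of $\GL_2(\Q_p)$ has no invariant extension to all matrices. Thus $\Ext^i_{G(\A_f)}(M,\chi_f\circ\det)=0$ for $i>0$.

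It follows that $\Ext^1(M_G,\chi_f\circ\det)=\oH^2(G(\A_f);\chi_f\circ\det)$. This is zero unless $\chi_f=1$. In that case $F$ is trivial, and the determinant identifies the group with $\oH^2(\Q^\times;\C)$. Compare the sequences
\[
0\to M_B\to M\to\CS(X_f)\to0\quad\text{and}\quad0\to M_G\to M\to\C\to0.
\]
It suffices to see that $\oH^2(\Q^\times;\C)$ injects into $\oH^2(B(\Q);\CS(X_f)^*)$. This is clear on restriction to the diagonal matrices that fix $X$ pointwise. The claim follows.

In the first space we may replace $M_G$ by $M$, because $\pi_f$ has no extensions with the trivial representation. So $\CK_F\otimes\C$ embeds in $\bigoplus_\pi(M\otimes\pi_f^\vee)_{G(\A_f)}$. The local factors of a summand are twists of full theta lifts for the pair $(\GL_2,\GL_2)$. By Fang, Sun and Xue \cite{FSX}, the full theta lift of an irreducible $\varrho$ is $\varrho^\vee$, unless both $L(s,\varrho)$ and $L(s,\varrho^\vee)$ have a pole at $s=\frac12$. Here $\varrho$ is a unitary generic representation twisted by $|\det|^e$ with $|e|\geq1$, so one of the two has no pole. Hence each summand is $\pi_f$ or its dual, according to the convention for the action, twisted by a fixed power of $|\det|$. These are pairwise inequivalent, and Proposition \ref{two} is proved.

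\end{document}
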